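\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}
\usepackage[margin=27mm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{probA}{Problem~A}
\newtheorem*{probB}{Problem~B}
\newtheorem*{probC}{Problem~C}
\newtheorem*{probD}{Problem~D}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{Universal optimality of the Ford circles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider invariant random configurations of horocycles in the hyperbolic
plane, with energy $\sum e^{-s\ell}$ per unit area, where $\ell$ is the signed
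distance between two horocycles. We prove that for every $s>1$ the least energy
at density $\delta$ is
\[
\frac3\pi\Bigl(\frac{\pi\delta}3\Bigr)^{2s}\frac{\zeta(2s-1)}{\zeta(2s)},
\]
and that the rescaled Ford circles form the only minimizer. Hence they are the
unique ground state for every nonzero completely monotone function of distance
for which their energy is finite. The proof is a sharp linear programming bound
and uses no computer calculations.

We deduce the exact asymptotics of the minimal energy of point configurations of
small density, and show that the tilings $\{3,n\}$ are asymptotically optimal.
We also obtain a sharp inequality for the scattering matrix of any cofinite
Fuchsian group with cusps, in which equality characterizes the subgroups of the
modular group.
\end{abstract}

\maketitle

\section{Introduction}

In this paper we study ground states of repulsive pair interactions in the
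hyperbolic plane $\HH$. On a surface of constant curvature the natural
candidates are the vertex sets of the regular tilings $\{3,n\}$, in which $n$
triangles meet at a vertex. These tilings are spherical for $n\le5$, Euclidean
for $n=6$, and hyperbolic for $7\le n\le\infty$. For $n=\infty$ the vertices are
ideal, and the particles become horocycles, namely the Ford circles. The cases
$n\le6$ are known to be optimal for all completely monotone potentials at once.
Here we settle the case $n=\infty$.

\subsection*{Historical background}
A smooth function $p$ is completely monotone if $(-1)^kp^{(k)}\ge0$ for all
$k\ge0$. The following problem goes back to Cohn and Kumar \cite{CK07}, who
called its solutions universally optimal.

\begin{probA}
Find the configurations of a given size on a sphere, or of a given density in
$\R^d$, which minimize the energy for every completely monotone function of the
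squared Euclidean distance.
\end{probA}

Among the examples found in \cite{CK07} are the tetrahedron, the octahedron, the
icosahedron, and the lattice $\Z$. Cohn, Kumar, Miller, Radchenko, and Viazovska
\cite{CKMRV22} proved universal optimality of the $E_8$ and Leech lattices. The
triangular lattice is treated in the recent preprint \cite{OA26}. All these
proofs use sharp linear programming bounds.

In $\HH$, averages over large discs may depend on the center. We therefore follow
Bowen and Radin \cite{BR03}: a \emph{configuration} is a random locally finite
set whose law is invariant under $G=\mathrm{PSL}_2(\R)$. A set preserved by a
cofinite group $\Gamma$ is regarded as a configuration by moving it with a
Haar-random element of $G/\Gamma$.

\begin{probB}
Find the densest packing of $\HH$ by discs of a given radius, or by horodiscs.
\end{probB}

The bound of Fejes T\'oth \cite{FT53} is attained by the packings associated with
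$\{3,n\}$, and for horodiscs it equals $3/\pi$; see \cite{BR03,BMP26} for the
invariant setting and for uniqueness. The argument involves only neighboring
discs, so it does not apply to interactions of infinite range. Linear programming
bounds for Problem~B are due to Cohn and Zhao \cite{CZ14} in the periodic case
and to Wackenhuth \cite{Wa25} in general.

Let $m(x,x')$ be the midpoint of $x,x'\in\HH$, and let $U\subset\HH$ have area
one. The energy per unit area of a point configuration $X$ is
\[
W_s(X)=\E\sum_{x\ne x'\in X}e^{-s\,d(x,x')}\,\mathbf 1_U(m(x,x')).
\]
Here and below pairs are ordered. By invariance, the choice of $U$ is irrelevant.

\begin{probC}
For $s>1$ and $\rho>0$, find the infimum $w_s(\rho)$ of $W_s(X)$ over
configurations with $\rho$ points per unit area.
\end{probC}

\subsection*{The energy problem for horocycles}
As $\rho\to0$, Problem~C turns into a problem about horocycles. We use the upper
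half-plane model and identify the set of horocycles with
$\Xi=(\R^2\setminus\{0\})/\{\pm1\}$. A vector $v$ corresponds to the curve
$h_v(z)=1$, where
\[
h_v(z)=\frac{\Im z}{|v_2z-v_1|^2},\qquad h_{gv}(gz)=h_v(z)\quad(g\in G).
\]
If $c(v,w)=|\det(v,w)|$ is zero, the horocycles $v$ and $w$ are concentric.
Otherwise the geodesic joining their centers meets them at two points, with
midpoint $m(v,w)$, at the signed distance $\ell(v,w)=2\log c(v,w)$. This distance
is negative when the horodiscs overlap.

The density of a configuration $X\subset\Xi$ is the mean number of horodiscs
covering a point, $\delta=\E\,\#\{v\in X\colon h_v(i)\ge1\}$. For
$p\colon\R\to[0,\infty)$ put
\[
W(X,p)=\E\sum_{v\ne w\in X}p(\ell(v,w))\,\mathbf 1_U(m(v,w)),\qquad
W_s(X)=W(X,e^{-s\ell}).
\]
The energy is taken to be infinite if concentric pairs occur with positive
probability. We assume neither periodicity nor disjointness.

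\begin{probD}
For a completely monotone function $p$ on $\R$, minimize $W(X,p)$ over
configurations of horocycles of density $\delta$.
\end{probD}

As far as we know, no minimizer has been identified in Problem~C or Problem~D for
any~$s$.

The Ford circles are the primitive vectors of $\Z^2$. They are preserved by
$\mathrm{PSL}_2(\Z)$, which has covolume $\pi/3$, and they define a configuration
$\F$ of density $3/\pi$. Multiplying all vectors by $t$ divides the density by
$t^2$ and $W_s$ by $t^{4s}$. We write $\F_\delta$ for the multiple of $\F$ of
density $\delta$.

\subsection*{The main results}

\begin{thm}\label{thm-1}
Let $s>1$, and let $X$ be a configuration of horocycles of density
$\delta\in(0,\infty)$. Then
\begin{equation}\label{main}
W_s(X)\ge\frac3\pi\Bigl(\frac{\pi\delta}3\Bigr)^{2s}\frac{\zeta(2s-1)}{\zeta(2s)},
\end{equation}
with equality if and only if $X$ has the law of $\F_\delta$. Moreover,
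$\F_\delta$ is the unique solution of Problem~D for every completely monotone
$p\ne0$ with $W(\F_\delta,p)<\infty$.
\end{thm}

\begin{thm}\label{thm-2}
For every $s>1$,
\[
w_s(\rho)\sim\frac3\pi\Bigl(\frac{\pi^2\rho}3\Bigr)^{2s}
\frac{\zeta(2s-1)}{\zeta(2s)},\qquad\rho\to0.
\]
The vertex sets of the tilings $\{3,n\}$ attain this asymptotic value as
$n\to\infty$.
\end{thm}

We do not prove that $\{3,n\}$ is an exact minimizer in Problem~C for any finite
$n\ge7$.

\begin{rem}
As in \cite{CK07}, we construct a minorant of the potential which touches it at
the distances of the optimal configuration. Our contour integrals are those of
Viazovska \cite{Vi17}, here in dimension four (cf.\ \cite{FGH21}). The use of a
meromorphic quasimodular kernel to interpolate an exponential comes from
\cite{CKMRV22}. Positive definiteness of extremal functions is derived from
bounds on numbers of zeros in \cite{GIT21}, and computer-free proofs of the
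modular inequalities for sphere packing can be found in \cite{Lee24}. The new
steps are Lemma~\ref{lem-lp}, where a divisor sum reduces the hyperbolic problem
to a Euclidean interpolation problem, and the positivity arguments of
Sections~\ref{sec-sign} and~\ref{sec-proof}.
\end{rem}

\subsection*{Structure of the paper}
Section~\ref{sec-ha} collects the harmonic analysis and proves the linear
programming bound. In Section~\ref{sec-sign} we locate the sign changes of a
family of quasimodular forms. Theorem~\ref{thm-1} is proved in
Section~\ref{sec-proof} and Theorem~\ref{thm-2} in Section~\ref{sec-points}.
Section~\ref{sec-scat} gives the application to scattering matrices.

\section{Elements of harmonic analysis on horocycles}\label{sec-ha}

We denote hyperbolic area by $dA$ and integration along $\Re s=\sigma$ by
$\int_{(\sigma)}$. The notation $f\lesssim g$ means $f\le Cg$. Put
$h_v=h_v(i)=|v|^{-2}$ and
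\[
\widehat\theta(s)=\int_0^\infty\theta(t)t^{-s-1}\,dt,\qquad
\gamma(s)=\frac{\sqrt\pi\,\Gamma(s-1/2)}{\Gamma(s)},\qquad
\xi(s)=\pi^{-s/2}\Gamma(s/2)\zeta(s)=\xi(1-s).
\]

\subsection*{First and second moments}
The next two formulas are of Siegel--Veech type; cf.\ \cite{Ve98,BF22}. Let $X$
have density $\delta$. Its intensity measure is invariant, hence proportional to
Lebesgue measure, and so
\begin{equation}\label{mom1}
\E\sum_{v\in X}\theta(h_v)=\delta\,\widehat\theta(1).
\end{equation}
Suppose that $W_\sigma(X)<\infty$ for some $\sigma>1$. Define a locally finite
measure on $(0,\infty)$ by
\[
N_X(I)=\E\,\#\{(v,w)\in X^2\colon c(v,w)\in I,\ m(v,w)\in U\}.
\]
Then $W_s(X)=\int c^{-2s}\,dN_X(c)$, and we use this formula for complex $s$ too.

The group $G$ is unimodular and acts simply transitively on the pairs with a
given $c>0$. So the intensity measure of pairs is the product of $N_X$ and Haar
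measure. For $v=(1,0)$, $w=(0,c)$ and $z=x+it$ we have $h_v(z)=t$ and
$h_w(z)=t/(c^2|z|^2)$. Since $\int_\R(t/|z|^2)^s\,dx=\gamma(s)t^{1-s}$, we obtain
\begin{equation}\label{mom2}
\E\sum_{v\ne w}\theta(h_v)h_w^s=\gamma(s)W_s(X)\widehat\theta(s),\qquad\Re s>1.
\end{equation}
This holds if the terms are nonnegative or the expectation converges absolutely.

The modular group acts freely on pairs of distinct Ford circles. It has
$\varphi(n)$ orbits with $c=n$, where $\varphi$ is Euler's function. Thus
$N_\F$ has mass $3\varphi(n)/\pi$ at each $n\in\mathbb N$ and no other mass, and
\begin{equation}\label{ford}
W_s(\F)=\frac3\pi\,\frac{\zeta(2s-1)}{\zeta(2s)},\qquad
\gamma(s)W_s(\F)=\frac3\pi\,\frac{\xi(2s-1)}{\xi(2s)}.
\end{equation}

\begin{lem}\label{lem-fin}
If $W_s(X)<\infty$ and $1<\sigma<s$, then $W_\sigma(X)<\infty$.
\end{lem}

\begin{proof}
Let $\theta$ be the indicator of $[1/e,e]$ and $\Theta(z)=\sum_v\theta(h_v(z))$.
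By \eqref{mom1} and \eqref{mom2}, $\E\,\Theta(z)^2$ is a finite constant. If
$h_w\le1$, the horocycle $w$ has a point at distance $\log(1/h_w)$ from $i$, and
$\theta(h_w(z))=1$ on the unit disc about that point. Therefore
\[
\E\sum_{v\ne w,\ h_w\le1}\theta(h_v)h_w^\sigma\lesssim
\int_\HH e^{-\sigma d(i,z)}\,\E\,\Theta(i)\Theta(z)\,dA(z)<\infty
\]
by the Cauchy--Schwarz inequality. For $h_w>1$ we have $h_w^\sigma\le h_w^s$. It
remains to apply \eqref{mom2}.
\end{proof}

\subsection*{The Selberg transform and positive definiteness}
We need two classical facts. Let $\widetilde k(s)=\widetilde k(1-s)$ be
holomorphic and rapidly decreasing in a strip $1-\sigma\le\Re s\le\sigma$ with
$\sigma>1$. Then there is a kernel $k(z,z')$, depending only on $d(z,z')$ and
integrable in $z'$, such that
\begin{equation}\label{selberg}
\int_\HH k(z,z')h_v(z')^s\,dA(z')=\widetilde k(s)h_v(z)^s,\qquad0\le\Re s\le1,
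\end{equation}
with absolute convergence; see \cite[\S\,1.8]{Iw02}.

Next, a continuous invariant positive definite kernel on $\HH$ is an integral of
the spherical functions $P_{-s}(\cosh d)$ against a finite positive measure on
$\Sigma=\{\Re s=1/2\}\cup[1/2,1]$. This is the Bochner--Godement theorem; see
\cite{Ga67}. It applies to the covariance of any real square integrable field
$\Theta(z)=\sum_v\theta(h_v(z))$, because $G$ acts continuously on $L^2$ of the
law of $X$. Hence, if $\widetilde k\ge0$ on $\Sigma$, then
\begin{equation}\label{pd}
\int_\HH k(i,z)\,\E\,\Theta(i)\Theta(z)\,dA(z)\ge\widetilde k(1)\,(\E\,\Theta(i))^2.
\end{equation}

\subsection*{The linear programming bound}
For $\sigma>1$, let $\mathcal P_\sigma$ be the class of real continuous functions
$g$ on $(0,\infty)$ such that $\int_0^\infty|g(c)|c^{2\sigma-1}\,dc<\infty$ and
\begin{equation}\label{mellin}
\int_0^\infty g(c)c^u\,dc=\frac{\Gamma(u+1)}{(2\pi)^{u+1}}\,uH(u),\qquad
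\Re u=2\sigma-1,
\end{equation}
where

\smallbreak
(1) $H$ is even and holomorphic in $|\Re u|\le2\sigma-1$, and in this strip
$|H(u)|\lesssim e^{\pi|\Im u|/2}(1+|u|)^{-j}$ for every $j$;

\smallbreak
(2) $H\ge0$ on $i\R\cup[-1,1]$.

\smallbreak
With $\tau(n)$ the number of divisors of $n$, set
\[
L_X(g)=\int_0^\infty\sum_{n=1}^\infty\tau(n)g(nc)\,dN_X(c).
\]

\begin{lem}\label{lem-lp}
Let $X$ have density $\delta=3/\pi$, let $W_\sigma(X)<\infty$, and let
$g\in\mathcal P_\sigma$. Then $L_X(|g|)<\infty$ and $L_X(g)\ge L_\F(g)$.
\end{lem}

\begin{proof}
Put $K(s)=H(2s-1)$ and $\beta(s)=(2s-1)\xi(2s)$. The function $\beta$ is
holomorphic for $\Re s>0$. By Stirling's formula and (1), $K\beta^2$ decreases
rapidly in $1/2\le\Re s\le\sigma$. The duplication formula gives
\[
\beta(s)^2\gamma(s)=4\pi(2s-1)\Gamma(2s)(2\pi)^{-2s}\zeta(2s)^2.
\]
Mellin inversion in \eqref{mellin} now shows that $|g(c)|\lesssim c^{-2\sigma}$
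and
\begin{equation}\label{LX}
2\pi L_X(g)=\frac1{2\pi i}\int_{(\sigma)}K(s)\beta(s)^2\gamma(s)W_s(X)\,ds.
\end{equation}

For $X=\F$, by \eqref{ford}, the integrand equals
$-\delta K(s)\beta(s)\beta(1-s)$. Its only pole in the strip is $s=1$, where
$\gamma(s)W_s(\F)$ has residue $9/\pi^2=\delta^2$. Moving the line of
integration, we get
\begin{equation}\label{LF}
2\pi L_\F(g)=\delta^2K(1)\beta(1)^2-\frac\delta{2\pi}\int_\R(K|\beta|^2)(\tfrac12+it)\,dt.
\end{equation}

For a general $X$, take $\varepsilon>0$ and define real functions $\theta_1$,
$k$, $\theta_2$ by
\[
\widehat\theta_1(s)=\beta(s)e^{\varepsilon(s-1/2)^2},\qquad
\widetilde k(s)=K(s)e^{\varepsilon(s-1/2)^2},\qquad
\widehat\theta_2=\widetilde k\,\widehat\theta_1,
\]
so that $\theta_j(t)=\frac1{2\pi i}\int\widehat\theta_j(s)t^s\,ds$ along any
vertical line in $1/2\le\Re s\le\sigma$. Let
$\Theta_j(z)=\sum_v\theta_j(h_v(z))$. We have $|\theta_1(t)|\lesssim t^a$ for
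every $a>0$. So $\sum_v|\theta_1(h_v)|$ is square integrable by \eqref{mom1} and
\eqref{mom2}. Formula \eqref{selberg} on $\Re s=1/2$ gives
$\int k(i,z)\Theta_1(z)\,dA(z)=\Theta_2(i)$. Hence, by \eqref{pd} and (2),
\[
\E\,\Theta_1(i)\Theta_2(i)\ge\delta^2\,\widetilde k(1)\widehat\theta_1(1)^2.
\]
On the left we evaluate the terms $v=w$ by \eqref{mom1} and Parseval's identity,
and the other terms by \eqref{mom2}:
\[
\E\,\Theta_1(i)\Theta_2(i)=
\frac\delta{2\pi}\int_\R(\widetilde k\,|\widehat\theta_1|^2)(\tfrac12+it)\,dt
+\frac1{2\pi i}\int_{(\sigma)}\widetilde k(s)\widehat\theta_1(s)^2\gamma(s)W_s(X)\,ds.
\]
Let $\varepsilon\to0$. By dominated convergence, \eqref{LX} is not less than
\eqref{LF}.
\end{proof}

\section{Sign changes of quasimodular forms}\label{sec-sign}

Let $E_2$, $E_4$, $E_6$ be the Eisenstein series with constant term one, and let
$q=e^{2\pi iz}$. They are real on the lines $\Re z=0$ and $\Re z=1/2$. The
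function $E_4^3-E_6^2=1728\,q\prod(1-q^n)^{24}$ is positive on the first line and
negative on the second. We recall that
\begin{equation}\label{E2}
E_2(-1/z)=z^2\Bigl(E_2(z)+\frac6{\pi iz}\Bigr)
\end{equation}
and that, with $D=q\,d/dq$, Ramanujan's identities read
\[
12DE_2=E_2^2-E_4,\qquad3DE_4=E_2E_4-E_6,\qquad2DE_6=E_2E_6-E_4^2.
\]
Choose a branch $S=\sqrt{E_4}$ and put $r=E_6/S^3$, $\eta=E_2/S$. On a vertical
line, with $t=\Im z$, these identities become
\begin{equation}\label{ode}
\frac{dr}{dt}=\pi S(1-r^2),\qquad\frac{d\eta}{dt}=\frac{\pi S}6(\eta^2-2r\eta+1).
\end{equation}

On the imaginary axis we take $S>0$. There $r$ increases from $-1$ to $1$, and
$r(i/t)=-r(it)$. On the ray $z=1/2+it$, $t\ge1/2$, the only zero of $E_4$ is the
simple zero at $t=\sqrt3/2$. Above it we take $S>0$, and then $r>1$.

Let $F$ be the Gauss hypergeometric function. For $r\notin(-\infty,-1]$ put
\[
B(r)=2\,\frac{F(-\frac16,\frac16;1;x)}{F(\frac56,\frac16;1;x)},\qquad
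x=\frac{1-r}2,\qquad B^*(r)=\frac{1+r}{B(r)}.
\]

\begin{lem}\label{lem-B}
We have $\eta=B(r)-1$ on the imaginary axis and on the ray $z=1/2+it$,
$t>\sqrt3/2$. Each of the functions $B$, $B^*$ has the form
\begin{equation}\label{cbf}
\alpha_0+\alpha_1(1+r)+\int_{(1,\infty)}\frac{1+r}{t+r}\,d\nu(t),\qquad
\alpha_0,\alpha_1\ge0,\quad\nu\ge0.
\end{equation}
Moreover, $r\le B(r)-1<1$ for $-1<r<1$.
\end{lem}

\begin{proof}
Since $r=1-864q+\cdots$, the function $f=\eta-r$ is holomorphic in $r$ near
$r=1$. By \eqref{ode},
\[
(1-r^2)(6f'+5)=f^2,\qquad f(1)=0,
\]
and this determines its Taylor coefficients recursively. The Legendre function
$V(r)=F(\frac56,\frac16;1;x)$ satisfies $((1-r^2)V')'=\frac5{36}V$. Hence
$-6(1-r^2)V'/V$ solves the same problem and equals $f$. It follows that
$\eta+1=2(1-x)(V+6x\,dV/dx)/V$. By Euler's transformation,
\[
V+6x\,\frac{dV}{dx}=F(\tfrac56,\tfrac76;1;x)=(1-x)^{-1}F(-\tfrac16,\tfrac16;1;x).
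\]
So $\eta=B(r)-1$ for large $t$, and on both lines by analytic continuation.

By Euler's integral, $F(a,\frac16;1;x)$ is the mean of $(1-tx)^{-a}$ against a
probability measure on $0<t<1$. Thus $B>0$ on $(-1,\infty)$. If $\Im r>0$, then
$0<\arg(1-tx)<\pi$. So the numerator of $B$ has argument in $(0,\pi/6)$, the
denominator has argument in $(-5\pi/6,0)$, and $\Im B>0$. This means that $B$ is
a complete Bernstein function of $1+r$. Then so is $B^*$, and both have the form
\eqref{cbf}; see \cite[Theorem~6.2 and Proposition~7.1]{SSV12}. Finally, $B$ is
positive, concave and strictly increasing, with $B(1)=2$. This gives the last
assertion.
\end{proof}

Fix $y>1$. Put $r_0=r(iy)\in(0,1)$, $S_0=S(iy)$, $a=B(r_0)-1$ and $b=1-B(-r_0)$.
By Lemma~\ref{lem-B} and \eqref{E2},
\begin{equation}\label{ab}
r_0\le a<1,\qquad|b|<1,\qquad S_0a=E_2(iy),\qquad S_0b=E_2(iy)-\frac6{\pi y}.
\end{equation}
Define $\lambda$ and $\mu$ by
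\[
\lambda+\mu=1+ab,\qquad\lambda r_0^2+\mu=r_0(a+b).
\]
Since $1+ab>|a+b|$, we have
$(1-r_0^2)(\lambda-\mu)=(1+r_0^2)(1+ab)-2r_0(a+b)>0$. Therefore $\lambda>|\mu|$.

Our main object is the meromorphic quasimodular form of weight two
\begin{equation}\label{phi}
\phi_y=C\,\frac{E_2^2E_4E_6-E_2(\lambda E_6^2+\mu E_4^3)+ab\,E_4^2E_6}
{E_6^2-r_0^2E_4^3},\qquad C=\frac{\pi^2}{36}\,yS_0^2(1-r_0^2).
\end{equation}
Equivalently,
\begin{equation}\label{phiP}
\phi_y=\frac{CS\,P(r,\eta)}{r^2-r_0^2},\qquad
P(r,\eta)=r\eta^2-(\lambda r^2+\mu)\eta+abr.
\end{equation}
The denominator in \eqref{phi} vanishes exactly on the modular orbit of $iy$, and
its zeros are simple. We have $P(1,1)=0$ and
\begin{equation}\label{Pr0}
P(\pm r_0,\eta)=\pm r_0(\eta\mp a)(\eta\mp b).
\end{equation}
Hence $\phi_y=O(q)$ as $q\to0$, and $\phi_y$ is regular at $iy$ and $i/y$. In
particular, it has no poles on the imaginary axis. It has none on the ray
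$z=1/2+it$, $t\ge1/2$, where the denominator is positive.

\begin{thm}\label{thm-sign}
\textup{(i)} We have $\phi_y(it)\ge0$ for all $t>0$.

\textup{(ii)} There is $t_0\in[1/2,\sqrt3/2]$ such that $\phi_y(1/2+it)\ge0$ for
$1/2<t<t_0$, and $\phi_y(1/2+it)\le0$ for $t>t_0$.
\end{thm}

\begin{proof}
Since $ab=\lambda+\mu-1$, we have
\[
\frac{P(r,B-1)}B=rB+(\lambda r+\mu)B^*-(\lambda r^2+2r+\mu).
\]
This function vanishes at $\pm r_0$. So its quotient $Q(r)$ by $r^2-r_0^2$ is its
second divided difference at the nodes $r$, $r_0$, $-r_0$. The corresponding
divided difference of $1/(t+r)$ is $1/((t+r)(t^2-r_0^2))$. If $\nu$ and $\nu^*$
are the measures of $B$ and $B^*$ in \eqref{cbf}, we obtain
\[
Q(r)=\mathrm{const}+\int_{(1,\infty)}\frac{t-1}{(t+r)(t^2-r_0^2)}
\bigl(t\,d\nu(t)+(\lambda t-\mu)\,d\nu^*(t)\bigr).
\]
As $\lambda>|\mu|$, the function $Q$ is nonincreasing on $(-1,\infty)$. Also
$Q(1)=0$. Since $\phi_y=CSBQ$ on the two lines of Lemma~\ref{lem-B}, this proves
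(i) and shows that $\phi_y(1/2+it)\le0$ for $t>\sqrt3/2$.

Now let $1/2\le t<\sqrt3/2$. Here $E_4<0$. We take $S=i|S|$ and write $r=ix$,
$\eta=-if$ with real $x$ and $f$. At $z=(1+i)/2=-1/(i-1)$ we have $E_6=0$,
$E_4=-4E_4(i)$ and $E_2=6/\pi$. By \eqref{ode}, $x$ increases from $0$, and $f$
as a function of $x$ satisfies
\[
f'=\frac{f^2+2xf-1}{6(1+x^2)},\qquad f(0)=\frac3{\pi\sqrt{E_4(i)}}.
\]
The $q$-expansion gives $1<E_4(i)<3/2$, so $0.779<\sqrt6/\pi<f(0)<1$.

As long as $f\ge3/4$, we have $f'\ge(x-1/2)/(6(1+x^2))$. So $f$ can lose at most
$1/48$, and it never reaches $3/4$. Consequently $f'\ge-1/12$ and $xf'\ge-1/24$.
Also $f<1+x$, because at a point where $f=1+x$ we would have
$f'=(4x+3x^2)/(6(1+x^2))<1$. These bounds give, for $x>0$,
\begin{equation}\label{mono}
(xf)'>\frac{2f}3,\qquad(f^2)'\ge-\frac f6,\qquad
\frac{xf'}f<\frac{x(1+3x)}{6(1+x^2)}<1.
\end{equation}
The last inequality says that $x/f$ increases.

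By \eqref{phiP},
\[
\phi_y=\frac{C|S|f}{x^2+r_0^2}\,Z(x),\qquad Z(x)=\mu-\lambda x^2-xf+ab\,\frac xf.
\]
If $b\le0$, then $ab\le0$, and $Z$ decreases by \eqref{mono}. If $b>0$, then
$\lambda>(1+ab)/2>1/2$, and \eqref{ab} gives
\[
(1-r_0^2)\mu=r_0\bigl(a+b-r_0(1+ab)\bigr)\ge r_0b(1-a^2)>0.
\]
In this case $fZ/x=\mu f/x-(\lambda xf+f^2)+ab$ decreases by \eqref{mono}. In
both cases $Z$ changes sign at most once, from plus to minus. This proves (ii).
\end{proof}

\section{Proof of Theorem~\ref{thm-1}}\label{sec-proof}

We first construct minorants of exponentials.

\begin{lem}\label{lem-g}
For every $y>1$ there is a function $g_y$, belonging to $\mathcal P_\sigma$ for
all $\sigma>1$, such that $R_y(c)=e^{-2\pi cy}-g_y(c)$ vanishes at the positive
integers and is positive at all other $c>0$.
\end{lem}

\begin{proof}
Write $\phi=\phi_y$ and $\psi(z)=\phi(-1/z)$. Let $\Phi(z,T)$ be the expression
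\eqref{phi} with $E_2$ replaced by a variable $T$. It is quadratic in $T$ and
$1$-periodic in $z$, and \eqref{E2} gives
\begin{equation}\label{psi}
\psi(z)=z^2\,\Phi\Bigl(z,E_2(z)+\frac6{\pi iz}\Bigr).
\end{equation}
Thus $\psi$ is a quadratic polynomial in $z$ with periodic coefficients, the
leading one being $\phi$. Hence
\begin{equation}\label{fe}
\psi(z+1)+\psi(z-1)=2\psi(z)+2\phi(z).
\end{equation}
For a function $f$ on $\HH$ put
\[
I(f)=\frac1i\Bigl(\int_1^i\psi(z-1)f\,dz+\int_{-1}^i\psi(z+1)f\,dz
-2\int_0^i\psi f\,dz+2\int_i^{i\infty}\phi f\,dz\Bigr).
\]
The first two paths follow the unit circle, and the last two follow the imaginary
axis. On the arcs,
\begin{equation}\label{alpha}
\psi(ie^{\pm i\theta}\pm1)=\phi\Bigl(\frac12+\frac i2\tan\Bigl(\frac\pi4+\frac\theta2\Bigr)\Bigr)
=:-\alpha(\theta),\qquad0\le\theta<\frac\pi2.
\end{equation}
So there are no poles on the paths. The factors multiplying $f$ decay faster than
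any power at $0$, $\pm1$ and $i\infty$. We define
\[
g_y(c)=I(e^{2\pi icz}),\qquad c\ge0.
\]
This function is continuous on $[0,\infty)$.

\subsection*{Interpolation at the integers}
We claim that
\begin{equation}\label{R}
R_y(c)=4\sin^2(\pi c)\int_0^\infty\psi(it)e^{-2\pi ct}\,dt,\qquad c>0.
\end{equation}
We begin with the residue of $\psi(z+n)$, $n=\pm1$, at $z=iy$. Put
$T=E_2(iy)+6/(\pi i(iy+n))$. By \eqref{psi}, \eqref{Pr0} and \eqref{ab}, the
numerator of $\psi(z+n)$ at $iy$ is
\[
CS_0^5r_0\,(iy+n)^2(T-S_0a)(T-S_0b)=CS_0^5r_0\,\frac{36n}{\pi^2iy}.
\]
By \eqref{ode}, the denominator $S^6(r^2-r_0^2)$ has derivative
$-2\pi iS_0^7r_0(1-r_0^2)$ there. With our choice of $C$, the residue equals
$n/(2\pi)$.

Let $f=e^{2\pi icz}$. The right-hand side of \eqref{R} is
\[
\frac1i\Bigl(2\int_0^{i\infty}\psi f\,dz-\int_1^{1+i\infty}\psi(z-1)f\,dz
-\int_{-1}^{-1+i\infty}\psi(z+1)f\,dz\Bigr).
\]
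The orbit of $iy$ lies on the edges of the Farey tessellation, so it misses the
regions $0<\pm\Re z<1$, $|z|>1$. The integrands decay at $\pm1$ and at $i\infty$
within these regions. We may therefore replace the vertical ray from $\pm1$ by
the arc from $\pm1$ to $i$, followed by a path $J_\pm$ from $i$ to $i\infty$.
Here $J_+$ and $J_-$ follow the imaginary axis and pass just to the right and
just to the left of $iy$, respectively. After adding $g_y(c)$ the arcs cancel,
and by \eqref{fe} the sum equals
\[
\frac1i\Bigl(\int_{J_-}-\int_{J_+}\Bigr)\psi(z-1)f\,dz
=-2\pi\operatorname*{Res}_{z=iy}\psi(z-1)f(z)=e^{-2\pi cy}.
\]
This proves \eqref{R}. By Theorem~\ref{thm-sign}\,(i), $\psi(it)=\phi(i/t)\ge0$,
and $\psi$ is not identically zero. So $g_y$ is real and $R_y$ has the stated
signs.

\subsection*{The value at the origin}
We have $\phi=O(q)$, and $\partial_T\Phi(z,E_2(z))=C(1-ab)/(1-r_0^2)+O(q)$. By
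\eqref{psi} and \eqref{ab}, $\psi(it)=\kappa t+O(1)$ as $t\to\infty$, where
\[
\kappa=\frac{\pi y}6S_0^2(1-ab)=E_2(iy)+\frac{\pi y}6\bigl(E_4(iy)-E_2(iy)^2\bigr).
\]
Letting $c\to0$ in \eqref{R} gives $1-g_y(0)=\kappa$. Since
$E_2=1-24\sum\sigma_1(n)q^n$ and $E_4-E_2^2=-12DE_2$, we find that
\begin{equation}\label{g0}
-g_y(0)=24\sum_{n=1}^\infty\sigma_1(n)(2\pi ny-1)e^{-2\pi ny}>0.
\end{equation}

\subsection*{Positive definiteness}
Let $\Re u>-1$. By Fubini's theorem, the integral in \eqref{mellin} converges
absolutely for $g=g_y$, and $uH(u)=I((z/i)^{-u-1})$. Using \eqref{alpha}, and
substituting $z=i/t$ on the segment from $0$ to $i$, we get
\begin{equation}\label{H}
H(u)=2\int_0^{\pi/2}\alpha(\theta)\,\frac{\sin u\theta}u\,d\theta
-4\int_1^\infty\phi(it)\,\frac{\sinh(u\log t)}u\,\frac{dt}t.
\end{equation}
This is an even entire function. It satisfies condition (1), because $\alpha$
vanishes to infinite order at $\pi/2$. Further, by \eqref{g0},
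\[
H(1)=H(-1)=-I(1)=-g_y(0)>0.
\]
We prove condition (2) by showing that $H(u)\ge H(1)$ whenever $u^2$ is real and
$u^2\le1$.

For such $u$ and $t\ge1$ we have $\sinh(u\log t)/u\le\sinh(\log t)$. Since
$\phi(it)\ge0$, the second integral in \eqref{H} is largest at $u=1$. Its value
there is nonnegative, so $H(1)>0$ implies
\[
\int_0^{\pi/2}\alpha(\theta)\sin\theta\,d\theta>0.
\]
Put $\omega(\theta)=\sin(u\theta)/(u\sin\theta)$. Then $\omega(0)=1$ and
\[
(\omega'(\theta)\sin^2\theta)'=(1-u^2)\sin\theta\,\frac{\sin u\theta}u\ge0,
\]
so $\omega$ is nondecreasing on $[0,\pi/2]$. By Theorem~\ref{thm-sign}\,(ii),
there is $\theta_0$ such that $\alpha\le0$ to the left of $\theta_0$ and
$\alpha\ge0$ to the right. Therefore
\[
\int_0^{\pi/2}\alpha\,\omega\sin\theta\,d\theta
\ge\omega(\theta_0)\int_0^{\pi/2}\alpha\sin\theta\,d\theta
\ge\int_0^{\pi/2}\alpha\sin\theta\,d\theta.
\]
Thus the first integral in \eqref{H} is smallest at $u=1$, and $H(u)\ge H(1)>0$.
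\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-1}]
By scaling we may assume that $\delta=3/\pi$. By \eqref{ford}, $\F$ gives
equality in \eqref{main}. Let $W_s(X)<\infty$ and choose $\sigma\in(1,s)$. By
Lemma~\ref{lem-fin}, we can apply Lemma~\ref{lem-lp} to $X$.

\subsection*{Lower bound}
Put $\varkappa=2s-1$. Splitting the integral
$\int_0^\infty y^\varkappa e^{-2\pi cy}\,dy$ at $y=1$, we write
\begin{equation}\label{split}
\frac{\Gamma(2s)}{(2\pi c)^{2s}}=g_*(c)+\int_1^\infty(y^\varkappa+y^{-\varkappa})e^{-2\pi cy}\,dy,
\end{equation}
where
\[
g_*(c)=\int_1^\infty y^{-\varkappa}\bigl(y^{-2}e^{-2\pi c/y}-e^{-2\pi cy}\bigr)\,dy.
\]
For $g_*$, formula \eqref{mellin} holds with $H(u)=2/(\varkappa^2-u^2)$. Hence
$g_*\in\mathcal P_\sigma$ and $L_X(g_*)\ge L_\F(g_*)$.

The measure $N_\F$ is carried by the integers, so $L_\F(R_y)=0$. Lemmas
\ref{lem-lp} and \ref{lem-g} then give
\[
L_X(e^{-2\pi cy})-L_\F(e^{-2\pi cy})\ge L_X(R_y)\ge\int R_y\,dN_X,\qquad y>1.
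\]
Apply $L_X$ and $L_\F$ to \eqref{split}, using Tonelli's theorem for the integral
in $y$, and subtract. All terms are finite, and we obtain
\begin{equation}\label{gap}
\frac{\Gamma(2s)\zeta(2s)^2}{(2\pi)^{2s}}\bigl(W_s(X)-W_s(\F)\bigr)
\ge\int_1^\infty(y^\varkappa+y^{-\varkappa})\int R_y\,dN_X\,dy\ge0.
\end{equation}
This is \eqref{main}.

\subsection*{Uniqueness of the minimizer}
Suppose that $W_s(X)=W_s(\F)$. By \eqref{gap} and Lemma~\ref{lem-g}, almost
surely $c(v,w)$ is a positive integer for all $v\ne w$ in $X$. There is no
invariant probability measure on $\Xi$, so almost surely $X$ is empty or has at
least two elements. In the latter case its vectors generate a group $\Lambda$ on
which the determinant is integer valued and not identically zero. Such a group is
a lattice, and its covolume $j$ is a positive integer.

Conditionally on $j$, the law of $j^{-1/2}\Lambda$ is invariant, so it is the
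Haar measure on unimodular lattices. Thus the primitive vectors of $\Lambda$ form
a Ford configuration $X'$ of density $3/(\pi j)$. Each element of $X$ is an
integer multiple of an element of $X'$, and distinct elements of $X$ give
distinct elements of $X'$. Hence, for every $T>0$,
\begin{equation}\label{count}
\#\{v\in X\colon|v|^2\le T\}\le\#\{v\in X'\colon|v|^2\le T\}.
\end{equation}
By \eqref{mom1}, the means of the two sides are $3T/\pi$ and
$(3T/\pi)\,\E(j^{-1}\mathbf 1_{X\ne\varnothing})$. So almost surely
$X\ne\varnothing$, $j=1$, and \eqref{count} is an equality for all rational $T$.
This forces $X=X'$, and $X$ has the law of $\F$.

\subsection*{Completely monotone potentials}
By the Bernstein--Widder theorem, a completely monotone function on $\R$ has the
form $p(\ell)=\int_{[0,\infty)}e^{-s\ell}\,d\nu(s)$ with $\nu\ge0$. Since
$W_s(\F)=\infty$ for $s\le1$, finiteness of $W(\F,p)$ implies $\nu([0,1])=0$. Now
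$W(X,p)=\int W_s(X)\,d\nu(s)$, and both optimality and uniqueness follow from the
case already proved.
\end{proof}

\section{Point configurations of small density}\label{sec-points}

In this section we use the hyperboloid model. Let $[v,w]=v_3w_3-v_1w_1-v_2w_2$
and
\[
\mathcal C=\{v\in\R^3\colon[v,v]\ge0,\ v_3>0\}.
\]
Then $\HH=\{x\in\mathcal C\colon[x,x]=1\}$ and $\cosh d(x,x')=[x,x']$. The space
$\Xi$ is the light cone $[v,v]=0$, with $h_v(x)=1/[x,v]$ and $[v,w]=2c(v,w)^2$.
For points and for horocycles alike,
\[
m(v,w)=\frac{v+w}{[v+w,v+w]^{1/2}}.
\]
Fix a continuous compactly supported function $\chi\ge0$ on $\HH$ with integral
one. For an invariant point process $Y$ in $\mathcal C$ put
\[
\mathcal W(Y)=\E\sum_{v\ne w\in Y}([v,w]/2)^{-s}\chi(m(v,w)).
\]
For configurations of horocycles this is $W_s$.

\begin{proof}[Proof of Theorem~\ref{thm-2}]
Let $X_n$ have $\rho_n\to0$ points per unit area. Put
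$\varepsilon_n=2\pi^2\rho_n/3$ and $Y_n=\varepsilon_nX_n\subset\mathcal C$. Since
$e^d\le2\cosh d$,
\begin{equation}\label{compare}
W_s(X_n)\ge(\pi^2\rho_n/3)^{2s}\,\mathcal W(Y_n).
\end{equation}

\subsection*{Lower bound}
We show that $\liminf\mathcal W(Y_n)\ge W_s(\F)$. Passing to a subsequence, we
may assume that $\mathcal W(Y_n)$ has a finite limit. The disc $x_3\le T$ in
$\HH$ has area $2\pi(T-1)$, so
\begin{equation}\label{int}
\E\,\#\{v\in Y_n\colon v_3\le T\}=2\pi\rho_n(T/\varepsilon_n-1)_+\to3T/\pi.
\end{equation}
If $[v,w]=t$ and $v_3+w_3<T$, then $m(v,w)$ lies in the disc $x_3\le T/\sqrt{2t}$,
of area at most $2\pi T/\sqrt{2t}$. By invariance, the intensity measure of
$([v,w],m(v,w))$ is a product with area as its second factor. Therefore, for
every $\eta>0$ and uniformly in large $n$,
\begin{equation}\label{close}
\E\,\#\{v\ne w\in Y_n\colon[v,w]<\eta,\ v_3+w_3<T\}\lesssim T\eta^{s-1/2}.
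\end{equation}
As $[v,w]\le2v_3w_3$, this also bounds the second moments of the counts in
\eqref{int}.

By \eqref{int}, a subsequence of $Y_n$ converges in law, for the vague topology,
to an invariant point process $Y$. It lies in $\Xi$, since
$[v,v]=\varepsilon_n^2$ on $Y_n$. By uniform integrability its density is
$3/\pi$. Sums of a nonnegative lower semicontinuous function over pairs of
distinct particles are lower semicontinuous in the vague topology. Hence
\eqref{close} holds for $Y$, and letting $\eta\to0$ shows that $Y$ has no multiple
or concentric horocycles. For the same reason $W_s(Y)\le\lim\mathcal W(Y_n)$.
Theorem~\ref{thm-1} and \eqref{compare} now give the lower bound for $w_s(\rho)$.

\subsection*{Extremality of the tilings}
Let $X_n$ be the vertex set of $\{3,n\}$. Its triangles have area $\pi(1-6/n)$,
so $\rho_n=3/(\pi(n-6))$. Its edge length $d_n$ satisfies
$2\cosh(d_n/2)=1/\sin(\pi/n)$, and thus $\varepsilon_n^2\cosh d_n\to2$. Since
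$d_n\to\infty$, the ratio of the two sides of \eqref{compare} tends to one.

Place the tilings so that the rescaled vertices of one triangle converge to three
mutually tangent Ford circles. Reflection in an edge $v'v''$ sends the third
vertex $v$ of a triangle to $2\cos(2\pi/n)(v'+v'')-v$. For $n=\infty$ this rule
generates the Ford circles. So each Ford circle $v$ is a limit of rescaled
vertices $v_n$.

Conversely, suppose that rescaled vertices $w_n$ converge to $w\in\Xi$ along a
subsequence. By Dirichlet's approximation theorem there is a Ford circle $v$ with
$[v,w]<2$. Distinct rescaled vertices have product at least $2-o(1)$, so
$w_n=v_n$ for large $n$. Thus the rescaled vertex sets converge vaguely to the
Ford circles.

The associated configurations are obtained by moving a uniformly random unit
tangent vector, based in the chosen triangle, to a fixed position. The triangles
converge to an ideal triangle and their areas tend to $\pi$. Hence $Y_n\to\F$ in
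law. By the separation above, the number of points of $Y_n$ in a compact set is
bounded. So the part of $\mathcal W(Y_n)$ with $[v,w]\le\eta$ converges to the
corresponding part of $W_s(\F)$ whenever $\eta/2$ is not the square of an integer.

It remains to bound the tails. The open discs of radius $d_n/2$ about the vertices
are disjoint. For large $n$, if another vertex is within distance $D$ of a vertex
$x$, then its disc contains a unit disc lying within distance $D-d_n/2+2$ of $x$.
So there are $O(e^{D-d_n/2})$ such vertices. Both $\rho_n$ and $e^{-d_n/2}$ are
$O(\varepsilon_n)$. Consequently $Y_n$ has $O(\eta)$ pairs with $[v,w]\le\eta$
per unit area, and the pairs with $[v,w]>\eta$ contribute $O(\eta^{1-s})$ to
$\mathcal W(Y_n)$, uniformly in $n$. This proves $\mathcal W(Y_n)\to W_s(\F)$.

Finally, for $\rho_{n+1}<\rho\le\rho_n$ we delete points of $X_n$ independently
to reach the density $\rho$. This does not increase the energy, and
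$\rho_n/\rho_{n+1}\to1$.
\end{proof}

\section{An extremal property of the modular scattering matrix}\label{sec-scat}

Let $\Gamma\subset G$ be a cofinite Fuchsian group of covolume $V$, with
inequivalent cusps $\mathfrak a$ and scaling matrices $\sigma_{\mathfrak a}$. For
$s>1$ its scattering matrix has the entries
\[
\Phi_{\mathfrak{ab}}(s)=\gamma(s)\sum_{c>0}n_{\mathfrak{ab}}(c)\,c^{-2s}.
\]
Here $n_{\mathfrak{ab}}(c)$ counts the elements of
$\sigma_{\mathfrak a}^{-1}\Gamma\sigma_{\mathfrak b}$ with lower left entry $c$,
modulo integer translations on both sides \cite[\S\,3.4]{Iw02}. For the modular
group the only entry is $\xi(2s-1)/\xi(2s)$.

\begin{thm}
Let $s>1$, $l_{\mathfrak a}\ge0$ and $\sum l_{\mathfrak a}=1$. Then
\[
\sum_{\mathfrak a,\mathfrak b}(l_{\mathfrak a}l_{\mathfrak b})^s\,\Phi_{\mathfrak{ab}}(s)
\ge\Bigl(\frac\pi{3V}\Bigr)^{2s-1}\frac{\xi(2s-1)}{\xi(2s)}.
\]
Equality holds if and only if $\Gamma$ is conjugate to a subgroup of finite index
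in $\mathrm{PSL}_2(\Z)$ whose cusp widths are proportional to the numbers
$l_{\mathfrak a}$.
\end{thm}

\begin{proof}
Let $X$ be the union of the $\Gamma$-orbits of the vectors
$l_{\mathfrak a}^{-1/2}\sigma_{\mathfrak a}(1,0)$ with $l_{\mathfrak a}>0$. It
consists of the lifts of the closed horocycles of lengths $l_{\mathfrak a}$.
Unfolding shows that its density is $1/V$. The $\Gamma$-orbits of pairs are the
double cosets counted by $n_{\mathfrak{ab}}$, and each contributes $1/V$ pairs per
unit area. Hence
\[
V\gamma(s)W_s(X)=\sum_{\mathfrak a,\mathfrak b}(l_{\mathfrak a}l_{\mathfrak b})^s\,
\Phi_{\mathfrak{ab}}(s),
\]
and the inequality follows from \eqref{main}. Equality holds exactly when $X$ is
the set of primitive vectors of a lattice. The stabilizer of such a set is
conjugate to $\mathrm{PSL}_2(\Z)$. On the quotient by a subgroup of
$\mathrm{PSL}_2(\Z)$, the Ford circles project to closed horocycles whose lengths
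are the cusp widths.
\end{proof}

\begin{rem}
Taking all the weight at one cusp shows that every diagonal entry
$\Phi_{\mathfrak{aa}}(s)$ satisfies the same lower bound. In particular, among
groups with one cusp, the modular group minimizes $V^{2s-1}\Phi(s)$ for all $s>1$
simultaneously.
\end{rem}

\end{document}
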